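\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\e}{\mathbf{e}}
\newcommand{\tq}{\tilde q}\newcommand{\tc}{\tilde c}
\newcommand{\tom}{\tilde\omega}\newcommand{\tY}{\tilde Y}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title[Modularity and size of the quantum invariants]{On the Modularity and the Size of the Quantum Invariants of 3-Manifolds for All Gauge Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We regard the Witten--Reshetikhin--Turaev invariant of an arbitrary closed oriented 3-manifold, for an arbitrary simple Lie algebra, as a function on $\Q$. We prove that it is a component of a finite-dimensional vector whose $SL(2;\Z)$ cocycle continues meromorphically to the cut plane. This gives an exact asymptotic expansion at every root of unity. We also bound the invariant at $e^{2\pi i a/c}$ by the continued fraction of $a/c$. In particular almost all of its Galois conjugates have size at most $\exp(\log^4c)$.
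\end{abstract}

\maketitle

\section{Introduction}

The Witten--Reshetikhin--Turaev (WRT) invariant~\cite{Wit,RT} of a closed 3-manifold takes a value at each root of unity, and is thus a function on $\Q$. The path integral predicts its behavior along the sequence $1/N$. Lawrence and Zagier~\cite{LZ} found a much stronger structure for the Poincar\'e sphere: the SU(2) invariant is the boundary value of an Eichler integral, so that it is modular up to an analytic correction. Hikami~\cite{Hik} proved the same for the quotients of $S^3$ by the non-abelian finite subgroups of SU(2), and deduced exact asymptotic expansions. These are among the first examples of quantum modular forms~\cite{Zag}.

Eichler integrals are too small to describe a general manifold, whose invariant is expected to grow exponentially along some sequences of roots of unity~\cite{CY}. Garoufalidis and Zagier~\cite{GZ} proposed the right replacement. A quantum invariant should be one entry of a vector on $\Q$ whose modular transformations are given by matrices analytic in a cut plane. For closed manifolds this has been studied by Wheeler~\cite{Whe} for one hyperbolic surgery on the figure-eight knot, by Murakami~\cite{Mur} for negative definite plumbings, and by Putrov and Singh~\cite{PS} for geometric manifolds. In higher rank there are asymptotic expansions for Seifert manifolds~\cite{HT}, and modularity results for the SU(3) $q$-series of Seifert manifolds with three singular fibers~\cite{CCPS}. Garoufalidis and Wheeler~\cite{GW} expect the mechanism to apply to all proper $q$-hypergeometric sums.

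We have two aims. The first is to prove this modularity with no restriction on the manifold or on the gauge group. The second is to use it to bound the invariant at all roots of unity.

Let $M$ be a closed oriented 3-manifold and $\g$ a complex simple Lie algebra. We write $\e(x)=e^{2\pi ix}$, and $\tau(x)$ for the WRT invariant of $(M,\g)$ at $q=\e(x)$; see Section~\ref{sec:WRT}. For an open interval $I\subset\R$ let $\mathcal K_I$ be the field of meromorphic functions on $(\C\setminus\R)\cup I$. A statement holds \emph{almost everywhere} (a.e.) on $I$ if it holds at all points of $I\cap\Q$ outside a set with no accumulation point in $I$.

\begin{theorem}\label{thm:main}
Suppose that $\tau$ is not zero a.e.\ on $\R$. There is a periodic function $\mathbf G:\Q\to\C^n$ with first component $\tau$ and with the following property. For every $\gamma\in SL(2;\Z)$ and every component $H$ of $\R\setminus\{\gamma^{-1}\infty\}$ there is a unique matrix $\Omega_\gamma\in GL(n;\mathcal K_H)$ such that
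\begin{equation}\label{cocycle}
\mathbf G(\gamma x)=\Omega_\gamma(x)\,\mathbf G(x)\qquad\text{a.e.\ on }H .
\end{equation}
These matrices satisfy $\Omega_{\gamma\gamma'}(x)=\Omega_\gamma(\gamma'x)\,\Omega_{\gamma'}(x)$ on every interval on which both sides are defined.
\end{theorem}

An exact asymptotic expansion of $\tau$ near every rational point follows (Corollary~\ref{cor:asym}).

For $a/c=[0;a_1,\dots,a_k]\in(0,1)$ in lowest terms put $\Sigma(a/c)=a_1+\dots+a_k$. The numbers $\tau(a/c)$ with fixed $c$ are the Galois conjugates of $\tau(1/c)$.

\begin{theorem}\label{thm:size}
There is a constant $C=C(M,\g)$ such that
\[
\log^+|\tau(a/c)|\le C\,\Sigma(a/c)\log c .
\]
Consequently $\sum_{a}\log^+|\tau(a/c)|=O(c\log^3c)$, where $a$ runs over the units modulo $c$. The proportion of these $a$ with $|\tau(a/c)|>\exp(\log^4c)$ tends to zero as $c\to\infty$.
\end{theorem}

Thus the exponential growth predicted by the volume conjectures is confined, in every rank, to roots of unity whose partial quotients have a very large sum. The link between modularity and continued fractions comes from Bettin and Drappeau~\cite{BD}, who treated the Kashaev invariants of several knots.

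The paper is arranged as follows. Section~\ref{sec:pre} introduces hypergeometric sums and the quantum dilogarithm. In Section~\ref{sec:WRT} we show that the WRT invariant is such a sum for every $\g$. In Section~\ref{sec:rec} we prove a reciprocity formula, which expresses $\tau(\gamma x)$ through finitely many functions of $x$ that do not depend on $\gamma$. The two theorems are deduced in Section~\ref{sec:mod}. The last section says what remains unproved.

\section{Preliminaries}\label{sec:pre}

\subsection{Hypergeometric sums}
For $n\in\Z$ we define $(z;q)_n$ by $(z;q)_0=1$ and $(z;q)_{n+1}=(1-zq^n)(z;q)_n$. For $\mu\ge1$ we have $1/(q^\mu;q)_n=0$ when $n\le-\mu$. Let $\mathcal R$ be the ring obtained from $\Q[q^{\pm1}]$ by inverting all $1-q^n$, $n\geq1$.

A function of an integer vector $c$ is \emph{hypergeometric} if it is a finite $\mathcal R$-linear combination of sums
\begin{equation}\label{hyp}
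\sum_{k:\,(c,k)\in P}(-1)^{\lambda(c,k)}q^{Q(c,k)}\prod_i(q^{h_i};q^{h_i})_{L_i(c,k)}^{\pm1}.
\end{equation}
Here $k$ is an integer vector, the $h_i$ are positive integers, $\lambda$ and $L_i$ are affine, and $Q$ has degree at most two, all with integer coefficients. The polyhedron $P$ is defined by finitely many integer affine inequalities, its fibers over $c$ are bounded, and $L_i\ge0$ on $P$. This class is closed under products, affine substitutions, and summation over such polyhedra.

\begin{lemma}\label{lem:normal}
A hypergeometric function of one variable $c\ge1$ is an $\mathcal R$-linear combination of sums
\begin{equation}\label{normal}
\sum_{0\le k_i\le\beta_ic}(-1)^{\lambda(c,k)}q^{Q(c,k)}\prod(zq;q)_{\ell(c,k)}^{\pm1},\qquad k\in\Z^d .
\end{equation}
The $\beta_i$ are positive integers, and $\lambda$ and $Q$ have no constant term. In each of the finitely many factors, $z$ is a root of unity and $\ell$ is one of the $2d$ forms $k_i$, $\beta_ic-k_i$.
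\end{lemma}

\begin{proof}
The fibers of $P$ lie in a box $|k_i|\le Cc$, which we translate to $[0,2Cc]$. For each $L_i$, and for each inequality $L\ge0$ defining $P$, introduce a new variable $k'\in[0,C'c]$ and a Kronecker delta setting $k'$ equal to that form. Now we sum over a box, and each factorial has a single variable as its argument. For $|n|\le B$ the $q$-binomial theorem gives
\[
\delta_{n,0}=\prod_\pm\frac{(q^{2\pm2n};q^2)_B}{(q^2;q^2)_B}
=\prod_\pm\sum_{l=0}^B\frac{(-1)^lq^{l(l+1)\pm2nl}}{(q^2;q^2)_l\,(q^2;q^2)_{B-l}} .
\]
We use this with $B=C''c$ to move each delta into the exponent. Finally $(q^h;q^h)_n=\prod_{z^h=1}(zq;q)_n$.
\end{proof}

\subsection{The quantum dilogarithm}
Let $\C'=\C\setminus(-\infty,0]$. For $j\in\C'$ put $b=\sqrt j$, with $\re b>0$. Faddeev's function
\[
\mathfrak f(z;j)=\frac{(\e(z);\e(j))_\infty}{(\e(z/j);\e(-1/j))_\infty},\qquad \operatorname{Im}j>0,
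\]
continues meromorphically to $\C\times\C'$. Its zeros and poles lie on the hypersurfaces $z=nj-k$, $n,k\in\Z$, that are read off from the product. Let $z=b(\sigma+iy)$ with $\sigma$ bounded. Then $\mathfrak f\to1$ as $y\to+\infty$, and $|\mathfrak f|\asymp|\e(-z(z-j+1)/2j)|$ as $y\to-\infty$, locally uniformly in $j$. See~\cite{Fad} and~\cite[Appendix]{AK}.

We need its version for a general modular transformation; compare~\cite{Dim,GW}. Fix
\[
\gamma=\begin{pmatrix}p&p'\\ s&t\end{pmatrix}\in SL(2;\Z),\quad s>0,\qquad j=sx+t,\quad q=\e(x),\quad \tq=\e(\gamma x).
\]
On the group $\mathcal Z=\C\times\Z/s\Z$, with elements $\zeta=(u,\nu)$, we have two characters and a symmetric bicharacter,
\[
Y(\zeta)=\e\Bigl(\frac{u-t\nu}s\Bigr),\qquad
\tY(\zeta)=\e\Bigl(\frac{u/j-\nu}s\Bigr),\qquad
\langle\zeta,\zeta'\rangle=\e\Bigl(-\frac{uu'}{sj}+\frac{t\nu\nu'}s\Bigr).
\]
Put $\omega=(j,1)$ and $\tom=(-1,-p)$. From $pt\equiv1\bmod s$ and $\gamma x=p/s-1/(sj)$ we get
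\begin{equation}\label{chars}
Y(n\omega+k\tom)=q^n,\quad \tY(n\omega+k\tom)=\tq^k,\quad
\langle\omega,\zeta\rangle=Y(\zeta)^{-1},\quad\langle\tom,\zeta\rangle=\tY(\zeta).
\end{equation}
The kernels of $Y$ and $\tY$ are $\Z\tom$ and $\Z\omega$. For $\operatorname{Im}x>0$ define $\Phi(\zeta)=(Y;q)_\infty/(\tY;\tq)_\infty$.

\begin{lemma}\label{lem:Phi}
The function $\Phi$ continues meromorphically to $\zeta\in\mathcal Z$, $j\in\C'$, and has the following properties.
\begin{enumerate}
\item $\Phi(\zeta+\omega)=\Phi(\zeta)/(1-Y)$ and $\Phi(\zeta+\tom)=(1-\tY)\,\Phi(\zeta)$.
\item Its divisor consists of the hypersurfaces $\zeta=n\omega+k\tom$. They are simple zeros for $n\le0<k$ and simple poles for $k\le0<n$; the others do not occur.
\item Let $u=b(\sigma+iy)$ with $\sigma$ bounded. Then $\Phi\to1$ as $y\to+\infty$, and $|\Phi|\asymp|\e(-u(u-j+1)/2sj)|$ as $y\to-\infty$.
\end{enumerate}
\end{lemma}

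\begin{proof}
For $0\le l<s$ let $0\le l'<s$ be determined by $\nu+l\equiv pl'\bmod s$, and put $z_l=(u+lj-l')/s$. Splitting both infinite products into residue classes modulo $s$ gives $\Phi=\prod_l\mathfrak f(z_l;j)$. This proves the continuation. Parts (1) and (2) can be read off when $\operatorname{Im}x>0$. As $l\mapsto l'$ is a permutation, $\sum_lz_l(z_l-j+1)$ differs from $u(u-j+1)/s$ by a quantity independent of $u$. This gives (3).
\end{proof}

\section{The Witten--Reshetikhin--Turaev Invariant}\label{sec:WRT}

We follow L\^e~\cite{Le}. Let $\Lambda\supset\Lambda_0$ be the weight and root lattices of $\g$, with $(\alpha,\alpha)=2$ for short roots. Let $\rho$ be the Weyl vector, and let $D$ be minimal with $D(\Lambda,\Lambda)\subset\Z$. The parameter of the quantum group is $v=q^D$, so our $q$ is the $q^{1/2D}$ of~\cite{Le}. For a framed link $L$ colored by irreducible modules $V(\lambda_1),V(\lambda_2),\dots$ we have the invariant $J_L(\lambda)\in\Z[q^{\pm1}]$. Put
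\[
Q_L(\lambda+\rho)=J_L(\lambda)\prod_i\dim_qV(\lambda_i).
\]

Let $x=a/c$ in lowest terms, $c>0$, and let $r=c/\gcd(c,2D)$ be the order of $v^2$. Let $F_L$ be the sum of $Q_L$ over the weights in the open fundamental alcove of $W\ltimes r\Lambda_0$, at $q=\e(x)$. If $M$ is obtained by surgery on $L$, then
\begin{equation}\label{deftau}
\tau(x)=\frac{F_L}{F_{U_+}^{\sigma_+}F_{U_-}^{\sigma_-}} .
\end{equation}
Here $U_\pm$ is the unknot with framing $\pm1$, and $\sigma_\pm$ count the positive and negative eigenvalues of the linking matrix. We put $\tau(x)=0$ if $F_{U_+}=0$, or if $r$ is less than the dual Coxeter number times the lacing number. The invariant is usually considered for $2D\mid c$; we use~\eqref{deftau} for all $c$.

Garoufalidis and L\^e~\cite{GL} proved that $J_L$ is $q$-holonomic for $\g\ne G_2$. We need a more explicit statement. Its proof evaluates words in divided powers, an idea used in type $A$ in~\cite{GLL}.

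\begin{prop}\label{prop:link}
For every $\g$ and $L$, the function $J_L(\lambda)$ of the dominant weights $\lambda_i$ is hypergeometric.
\end{prop}

\begin{proof}
Cut a diagram of $L$ into crossings, caps and cups. At each level we have a vector in a tensor product of modules $V(\lambda_i)$ and $V(\lambda_i)^*$. The first has a highest weight vector $\xi$, and the second has the dual lowest weight vector $\xi^*$.

Call such a family of vectors \emph{admissible} if it is a finite $\mathcal R$-linear combination of sums~\eqref{hyp}, with $c=\lambda$, in which the summand is multiplied by a pure tensor of vectors $w\xi$ and $w\xi^*$. Each $w$ is to be a word in divided powers $E_i^{(n)},F_i^{(n)}$, with a fixed sequence of letters and with exponents $n\ge0$ affine in $(\lambda,k)$. The weights of these vectors are affine in $(\lambda,k)$, so Cartan elements only change $Q$.

We show that each elementary tangle preserves admissibility. All new summation indices below may be bounded by a fixed linear function of $\lambda$, because higher divided powers act as zero. The formulas that we quote can be found in~\cite{Jan,Lus}.

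\emph{Root vectors.} We can apply a divided power to one factor. We can also apply it to two factors, since $\Delta(E_i^{(n)})$ is a sum of terms $E_i^{(l)}\otimes E_i^{(n-l)}$ with monomial and Cartan coefficients, and likewise for $F_i$. Lusztig's symmetry acts on vectors of $i$-weight $n$ by
\[
T_i=\sum_{-l_1+l_2-l_3=n}(-1)^{l_2}v_i^{\,l_2-l_1l_3}E_i^{(l_1)}F_i^{(l_2)}E_i^{(l_3)},
\]
where $v_i=v^{(\alpha_i,\alpha_i)/2}$. Its inverse and its other variants have the same shape. So we can apply the divided powers $E_\beta^{(n)},F_\beta^{(n)}$ of root vectors, which are conjugates of $E_i^{(n)},F_i^{(n)}$ by fixed words in the $T_i^{\pm1}$.

\emph{Crossings.} On vectors of weights $\mu,\mu'$, the $R$-matrix and its inverse are $v^{\pm(\mu,\mu')}$ composed with an ordered product over the positive roots of sums
\[
\sum_n(\pm1)^n\,v_\beta^{\pm n(n-1)/2}(v_\beta-v_\beta^{-1})^n[n]_\beta!\;E_\beta^{(n)}\otimes F_\beta^{(n)} .
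\]
The coefficient is $(v_\beta^2;v_\beta^2)_n$ times a sign and a monomial of the permitted form.

\emph{Caps.} By the formula for the antipode, a cap is a sign and a monomial times $\xi^*(w\xi)$ for a word $w$. We move all letters $E$ to the right. Here $E_i$ commutes with $F_{i'}$ for $i\neq i'$, and on vectors of $i$-weight $n$
\[
E_i^{(l)}F_i^{(l')}=\sum_{h}\qbinom{n+l-l'}{h}_iF_i^{(l'-h)}E_i^{(l-h)} .
\]
The number of moves depends only on the sequence of letters. The binomial is a term of the form~\eqref{hyp} on each of the regions $n+l-l'\ge h$ and $n+l-l'<0$, and is zero elsewhere. At the end $\xi^*(w\xi)$ is $1$ if all exponents vanish and $0$ otherwise.

\emph{Cups.} We use the extremal projector~\cite{KT,Mud}. On the zero weight space of a finite-dimensional module, the product over the positive roots in a convex order
\[
\Pi=\prod_\beta\ \sum_{n\ge0}(-1)^nv_\beta^{\pm n(t_\beta-1)}\qbinom{t_\beta+n}{n}_\beta^{-1}F_\beta^{(n)}E_\beta^{(n)},
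\qquad t_\beta=\langle\rho,\beta^\vee\rangle,
\]
is the projection onto the invariant vectors. The sign in the exponent depends on the choice of the $T_i$ and does not matter here. The invariants of $V\otimes V^*$ form a line, so the cup is a multiple of $\Pi(\xi\otimes\xi^*)$. To find the multiple, close the cup with a cap. The cap is an invariant functional, so it takes the same value on $\Pi(\xi\otimes\xi^*)$ and $\xi\otimes\xi^*$, namely $v^{\pm(2\rho,\lambda)}$. On the cup it takes the value $\dim_qV$, which is hypergeometric by Weyl's formula. Hence the cup is admissible. The same argument applies to $V^*\otimes V$.
\end{proof}

\begin{coro}\label{cor:tau}
There are a hypergeometric function $S(c)\in\Z[q^{\pm1}]$, an integer $w$, and a function $\chi(a,c)$ periodic in both variables, such that for all large $c$
\[
\tau(a/c)=\chi(a,c)\,c^{-w}\,S(c)\big|_{q=\e(a/c)} .
\]
\end{coro}

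\begin{proof}
At $q=\e(a/c)$, the function $Q_L$ is invariant in each variable under $W\ltimes r\Lambda_0$ and vanishes on the walls~\cite[First Symmetry Principle]{Le}. Let $S_L(c)$ be the sum of $Q_L$ over the weights whose coordinates in the basis of fundamental weights lie in $[1,|\Lambda/\Lambda_0|\,c]$. This box is a fundamental domain for a sublattice of $r\Lambda_0$. So $F_L$ is $S_L(c)$ times a factor depending only on $\gcd(c,2D)$, and $S_L$ is hypergeometric by Proposition~\ref{prop:link}.

By~\cite[\S2]{Le}, $F_{U_-}=\overline{F_{U_+}}$, and $F_{U_+}$ is a root of unity times $\mathcal G/\prod_{\alpha>0}(1-v^{2(\alpha,\rho)})$, where $\mathcal G=\sum_{\mu\in\Lambda/r\Lambda_0}v^{(\mu,\mu)}$. We have
\[
|\mathcal G|^2=|\Lambda/r\Lambda_0|\sum_\mu v^{(\mu,\mu)},
\]
where $\mu\in\Lambda/r\Lambda_0$ now satisfies $2D(\mu,\Lambda)\subset c\Z$. Write $\mu=c\mu'$. Then $\mu'$ lies in a fixed lattice and the summand is $\e(acD(\mu',\mu'))$. So the last sum is periodic in $a$ and $c$. It remains to multiply the numerator and denominator of~\eqref{deftau} by $F_{U_-}^{\sigma_+}F_{U_+}^{\sigma_-}$.
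\end{proof}

\section{A Reciprocity Formula}\label{sec:rec}

The next statement is the core of the paper. The vector $\mathbf F$ in it does not depend on $\gamma$.

\begin{prop}\label{prop:rec}
There is an integer $m\geq1$ with the following property. For each $0<\delta<1$ there is a vector-valued function $\mathbf F^\delta$ on $\Q$, of period $m$, such that for every $\gamma\in SL(2;\Z)$
\begin{equation}\label{rec}
\tau(\gamma x)=\mathbf w^\delta_\gamma(x)\,\mathbf F^\delta(x)\qquad\text{a.e.\ on }\{sx+t>\delta\}.
\end{equation}
The row $\mathbf w^\delta_\gamma$ is meromorphic on $\{x: sx+t\in\C',\ |sx+t|>\delta\}$, and is holomorphic at the irrational real points of this set.
\end{prop}

Replacing a $q$-hypergeometric sum by an integral of quantum dilogarithms, and factorizing the integral at rational points, goes back to Garoufalidis and Kashaev~\cite{GK}. We go in the opposite direction, and obtain the sum at $\tq$ from sums at $q$ and integrals. The identity that we use is a $q$-analogue of the twisted period relations~\cite{CM}. The rational factor $\varphi$ below is of the kind used in~\cite{GGMW}.

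The proof occupies the rest of the section. We begin with $s>0$, and with one sum~\eqref{normal} occurring in the function $S$ of Corollary~\ref{cor:tau}.

\subsection{The summand and its two partners}
Multiply the summand of~\eqref{normal} by $(q;q)_\ell/(q;q)_\ell$ for each of the $2d$ forms $\ell$. We call the $2d$ new denominators \emph{walls} and all other factors \emph{free}. Because of the walls we may sum over all of $\Z^d$. Let $m$ be an even multiple of the periods of $\chi$ and of the orders of the roots of unity $z$ in all the sums.

Let $x_0=a/c$ with $sx_0+t>\delta$. The denominator of $\gamma x_0$ is $\tc=sa+tc$. For small $\eta$ put
\[
x=\frac{a+\eta}c,\qquad\varepsilon=i\eta^E,\qquad \zeta_0=c\,\omega+\tc\,\tom=(s\eta,0),
\]
where $E$ is a large integer. For $z=\e(l/m)$, $0\le l<m$, put
\[
\xi_z=\Bigl(\frac{jsl}m+s\varepsilon,\,0\Bigr)-\Bigl\lfloor\frac{sl}m\Bigr\rfloor\omega .
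\]
With braces denoting the fractional part, we have
\begin{equation}\label{yz}
\tilde y_z:=\tY(\xi_z)=z\,\e(\varepsilon/j),\qquad y_z:=Y(\xi_z)=\e\Bigl(\Bigl\{\frac{sl}m\Bigr\}x+\frac{tl}m+\varepsilon\Bigr),
\end{equation}
and the first coordinate of $\xi_z$ is $\{sl/m\}j+s\varepsilon$.

For $k,n\in\Z^d$ and $\zeta\in\mathcal Z^d$ we abbreviate $\ell(k)=\ell(\tc,k)$, $\ell(n)=\ell(c,n)$ and $\ell(\zeta)=\ell(\zeta_0,\zeta)$, and likewise for other forms. Consider the perturbed summand
\[
h(k)=\tilde y_{-1}^{\lambda(k)}\,\tq^{Q(k)}\prod_{\rm free}(\tilde y_z\tq;\tq)_{\ell(k)}^{\pm1}\prod_\ell\frac1{(\tq;\tq)_{\ell(k)}} .
\]
At $\eta=0$ the number $\tq$ has order $\tc$. So a Pochhammer symbol of length at most $\beta_i\tc$ has at most $\beta_i$ vanishing factors, and the unperturbed terms have poles in $\eta$ of order at most some $P_0$ independent of $\gamma,a,c$. The perturbation multiplies each term by $1+O(\eta^{E-1})$. We fix $E=P_0+2$. Then
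\begin{equation}\label{perturb}
\sum_kh(k)=\bigl(\text{the sum~\eqref{normal} at $\tc$ and $\tq$}\bigr)+O(\eta).
\end{equation}

Write $Q=Q_2+Q_1$, with $Q_1$ linear and $Q_2=\sum_{0\le i\le i'\le d}A_{ii'}k_ik_{i'}$, where the index $0$ stands for the variable $c$. Put $\mu=2d+8$ and
\[
\varphi(Y)=Y^{-N}(1-y_1Y)^{2N},
\]
where $N$ will be chosen in \S\ref{sub:contour}. Write $X_i=q^{n_i}$ and $Y_i=Y(\zeta_i)$. For $l\ge0$ define
\begin{align*}
f_l(n)&=y_{-1}^{\lambda(n)}q^{Q_2(n)}\prod_{\rm free}(y_z;q)_{\ell(n)}^{\pm1}\prod_\ell\frac1{(q^\mu;q)_{\ell(n)+l}}\prod_i\varphi(X_i),\\
g_l(\zeta)&=\frac{G(\zeta)}{C_0}\prod_{\rm free}\Phi(\ell(\zeta)+\tom+\xi_z)^{\pm1}\prod_\ell\frac1{\Phi(\ell(\zeta)+\tom+(\mu-l)\omega)}\prod_i\frac1{\varphi(Y_i)},
\end{align*}
where
\[
G=\langle\xi_{-1},\lambda(\zeta)\rangle\,\tY(Q_1(\zeta))\prod_{i\le i'}\langle\zeta_i,\zeta_{i'}\rangle^{A_{ii'}},\qquad
C_0=\Phi(\tom+\mu\omega)^{-2d}\prod_{\rm free}\Phi(\tom+\xi_z)^{\pm1}.
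\]
The function $f_l$ has finite support. The function $g_l$ depends on $a$ and $c$ only through $(x,\eta)$, and makes sense when these are independent variables.

Let $\eta\ne0$ be real with $x$ irrational. Then $|y_z|\neq1$, so the free factors of $f_l$ are finite and non-zero. By~\eqref{chars} and Lemma~\ref{lem:Phi},
\begin{equation}\label{fg}
f_0(n)\,g_0(n\omega+k\tom)=h(k)\qquad\text{if }\ell(n)>-\mu\text{ for all }\ell .
\end{equation}
Also, if $f_0$ is multiplied by the rational function $R_i(X)$ under $n_i\mapsto n_i+1$, then $g_0$ is divided by $R_i(Y)$ under $\zeta_i\mapsto\zeta_i+\omega$. Here we use $q^c=\e(\eta)=Y(\zeta_0)$.

\subsection{A Koszul cocycle}
We write $X^\ell$ for $X_i$ or $\e(\beta_i\eta)/X_i$, according as $\ell$ is $k_i$ or $\beta_ic-k_i$, and similarly $Y^\ell$. Let $\mathcal A$ be the ring of Laurent polynomials in the symbols $q,\e(\eta),y_z,X_i,Y_i$, with all binomials
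\begin{equation}\label{binom}
1-y_zq^rX^\ell,\qquad 1-y_zq^rY^\ell\qquad(r\in\Z)
\end{equation}
inverted. Let $T_i$ be the simultaneous shift $(n_i,\zeta_i)\mapsto(n_i+1,\zeta_i+\omega)$.

Both $f_lg_l$ and $T_i(f_lg_l)$ are multiples of $f_{l+1}g_{l+1}$ by elements of $\mathcal A$. Using these relations we form the increasing union of free modules of rank one
\[
\mathcal M=\bigcup_l\mathcal A\,f_lg_l .
\]
It carries the commuting operators $a_i=1-Y_i/X_i$ and $b_i=T_i-1$. It is independent of $\gamma,a,c$, and its elements define functions of $(n,\zeta)$.

Say that $\psi f_lg_l$ has \emph{size} at most $l$ if the denominator of $\psi$ involves only binomials~\eqref{binom} with $|r|\le l$, and if the poles of $\psi$ at $Y_i=0$ and $Y_i=\infty$ have order at most $Kl$. We can choose $K$ so that each $T_i$ raises the size by at most one. We can choose it \emph{independently of $N$}, since $\varphi(Y)/\varphi(qY)$ is finite and non-zero at $0$ and $\infty$.

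Consider $\mathcal M$ tensored with the exterior algebra on generators $A_1,B_1,\dots,A_d,B_d$, with differential $d_A+d_B=\sum a_iA_i+\sum b_iB_i$.

\begin{lemma}\label{lem:koszul}
There is a cocycle $\theta$ of degree $d$ whose coefficient of $A_1\cdots A_d$ is $f_0g_0$, and all of whose coefficients have size at most $d$.
\end{lemma}

\begin{proof}
On each $\mathcal Af_lg_l$ the differential $d_A$ is the Koszul differential of the regular sequence $a_1,\dots,a_d$. A closed element of degree less than $d$ in the $A_i$ is exact, and an element of top degree is exact if it vanishes at $Y=X$. A primitive is obtained from the operations $\psi\mapsto\psi|_{Y_i=X_i}$ and $\psi\mapsto(\psi-\psi|_{Y_i=X_i})/a_i$, which do not raise the size.

Start with $\theta_0=f_0g_0A_1\cdots A_d$. We have $T_i(f_0g_0)=R_i(X)R_i(Y)^{-1}f_0g_0$, so $d_B\theta_0$ vanishes at $Y=X$. Hence $d_B\theta_0=-d_A\theta_1$ with $\theta_1$ of size at most one. Then $d_B\theta_1$ is $d_A$-closed, and we continue in the same way. The sum $\theta_0+\dots+\theta_d$ is the cocycle.
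\end{proof}

\subsection{The contour}\label{sub:contour}
Let $j\in\C'$ with $|j|>\delta$, and let $\eta$ be small and generic. Consider an element of size at most $l\le d+1$ as a function of $\zeta_i=(u,\nu)$. The poles coming from the walls have $|\re(u/b)|>(d+6)\re b$. By Lemma~\ref{lem:Phi} all other poles lie at points where
\[
\ell(\zeta)+\tom+\xi_z=n\omega+k\tom,\qquad\text{with }k\le0,\ n\ge-l\quad\text{or}\quad k\ge1,\ n\le l .
\]
If $\ell=k_i$ we label such a point \emph{right} when $k\le0$ and \emph{left} when $k\ge1$. If $\ell=\beta_ic-k_i$ we do the opposite. Different data $(\ell,z,n,k)$ give different points, and this is so in particular for small real $\eta\neq0$ and irrational $x$. The labels are invariant under translation by $\omega$.

Take a line $\re(u/b)=-\kappa$, with $0<\kappa<\re b$ generic, in each of the $s$ components of $\mathcal Z$. Only finitely many labeled points with $l=d+1$ are on the wrong side of it, and they have $|\re(u/b)|<(d+3)\re b$. Let $\Gamma_i$ be the union of the lines and of small circles around those points, oriented so that $\Gamma_i$ passes each point on the side given by its label. Both $\Gamma_i$ and $\Gamma_i+\omega$ lie in the band $|\re(u/b)|\le(d+5)\re b$.

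On this band write $u=b(\sigma+iy)$. Then
\[
\log|Y|=-\frac{2\pi y\re b}s+O(1),\qquad \log|\tY|=\frac{\log|Y|}{|j|}+O(1),\qquad
|\langle\zeta,\zeta'\rangle|=e^{2\pi(\sigma y'+\sigma'y)/s}.
\]
Together with Lemma~\ref{lem:Phi}(3), this bounds an element of size at most $d+1$, away from its poles, by a constant times
\[
\prod_i\max(|Y_i|,|Y_i|^{-1})^{K'-N}.
\]
The exponent $K'$ depends on $\delta$ and on the sum~\eqref{normal}, but not on $\gamma$ or $N$. We fix $N>K'$. All integrals below then converge absolutely and locally uniformly, also after differentiation.

\subsection{The identity}
Return to $x=(a+\eta)/c$ real and irrational. For each $k\in\Z$ there is exactly one $n=n(k)$ for which $n\omega+k\tom$ lies between the lines of $\Gamma_i$ and those of $\Gamma_i+\omega$. Define three operations in the variables $(n_i,\zeta_i)$:
\[
I_i\psi=\sum_{n_i}\int_{\Gamma_i}\psi\,du,\qquad
J_i\psi=I_i(\psi/a_i),\qquad
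E_i\psi=\sum_{k}\psi\bigl(n(k),\,n(k)\omega+k\tom\bigr).
\]
The sums are finite. The poles of $1/a_i$ are the points $n_i\omega+k\tom$, with residue $-s/2\pi i$. They are not labeled points, since $\operatorname{Im}\varepsilon\ne0$, and we take the circles of $\Gamma_i$ small enough to avoid them. On elements of size at most $d$, Cauchy's theorem gives
\begin{equation}\label{four}
I_ib_i=0,\qquad E_ia_i=0,\qquad J_ia_i=I_i,\qquad J_ib_i=\pm sE_i .
\end{equation}

Let $\theta^{(r)}$ be the coefficient of $B_1\cdots B_rA_{r+1}\cdots A_d$ in $\theta$, and put
\[
\Theta_r=I_1\cdots I_rE_{r+1}\cdots E_d\,\theta^{(r)} .
\]
The coefficient of $B_1\cdots B_rA_r\cdots A_d$ in the cocycle equation has the form
\[
b_r\theta^{(r-1)}\pm a_r\theta^{(r)}+\sum_{i<r}b_i(\cdots)+\sum_{i>r}a_i(\cdots)=0 .
\]
Apply $I_1\cdots I_{r-1}J_rE_{r+1}\cdots E_d$. By~\eqref{four} we get $\Theta_r=\pm s\,\Theta_{r-1}$, and therefore $\Theta_0=\pm s^{-d}\Theta_d$.

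We claim that $\Theta_0=\sum_kh(k)$. By~\eqref{fg} we need only look at the terms with $\ell(n)\le-\mu$ for some $\ell$. There $f_0(n)=0$ and $g_0$ is finite. The first coordinate of $\ell(\zeta)$ is $j\ell(n)-\ell(k)$, and it exceeds $-2j$. So $\ell(k)<0$, and $h(k)=0$ too.

The denominators in $\mathcal A$ separate $X$ from $Y$. Hence $\theta^{(d)}=\sum_\alpha\psi_\alpha(X)\psi'_\alpha(Y)f_dg_d$, a finite sum, and we have proved
\begin{equation}\label{exact}
\sum_kh(k)=\sum_\alpha F_\alpha\,W_\alpha(x,\eta),\qquad
F_\alpha=\sum_n\psi_\alpha f_d,\qquad
W_\alpha=\pm s^{-d}\int_{\Gamma_1\times\dots\times\Gamma_d}\psi'_\alpha g_d\,du .
\end{equation}

\subsection{The limit at a root of unity}
Both factors in~\eqref{exact} have poles at $\eta=0$. We show that their orders are bounded independently of $\gamma$ and $x_0$.

A term of $F_\alpha$ involves Pochhammer symbols of length $O(c)$, and $q$ has order $c$ at $\eta=0$. So a bounded number of its factors vanish there, each to order at most $E$. Hence
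\[
F_\alpha=\sum_{l\ge-P}F_{\alpha,l}(x_0)\,\eta^l
\]
with a uniform $P$. By~\eqref{yz} the coefficients have period $m$ in $x_0$, and depend on $\gamma$ only through $s$ and $t$ modulo $m$.

Now regard $x$ and $\eta$ as independent. The integrand of $W_\alpha$ is $G$ times a product of functions of one variable. Locally in $x$, each of these has finitely many poles in the band, at points
\[
u=r_1j+r_2-s\varepsilon\qquad\text{or}\qquad u=r_1j+r_2+s\varepsilon+s\beta_i\eta\qquad(r_1,r_2\in\Q).
\]
The integrals over the lines are holomorphic. The circles contribute residues, whose denominators are products of differences of these points. So $W_\alpha$ is meromorphic near $\eta=0$ for $j\in\C'$, $|j|>\delta$. It does not depend on the local choice of $\kappa$.

Remove the rational $j$ at which two different functions $r_1j+r_2$ in this finite list agree, and those at which two zeros or poles of the factors of $C_0$ collide at $\eta=0$. This is a discrete set. At any other $j$, each factor of the integrand contributes at most a simple pole to a given cluster of points. The differences within a cluster are $0$ or $\pm s(\beta_i\eta+2\varepsilon)$, and each factor of $C_0$ has order at most $E$ in $\eta$. The number of factors does not depend on $\gamma$. So there is a uniform $P'$ such that $\eta^{P'}W_\alpha$ is holomorphic at $(x,0)$ for all $x$ outside a discrete set of rational numbers. Write
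\[
W_\alpha=\sum_{l\ge-P'}W_{\alpha,l}(x)\,\eta^l .
\]
The $W_{\alpha,l}$ are meromorphic in $x$, with poles only in that set.

For $x_0$ outside this set, both sides of~\eqref{exact} are meromorphic in $\eta$ after the substitution $x=x_0+\eta/c$, so they agree identically. Multiply by the coefficients from $\mathcal R$, evaluated at $\tq$, and add up the sums~\eqref{normal} that make up $S$. These coefficients are holomorphic at $x_0$ for a.e.\ $x_0$, and at all irrational points. Now take the constant term in $\eta$. By~\eqref{perturb} the left side is $S(\tc)$ at $\e(\gamma x_0)$. The right side is a combination of the finitely many functions
\[
c^{-l'}F_{\alpha,l}(x_0),\qquad -P\le l\le P',\quad 0\le l'\le P+P',
\]
with coefficients of the kind required in Proposition~\ref{prop:rec}. We list these functions for all classes of $(s,t)$ modulo $m$.

For $s<0$ we apply the result to $-x$ and to $\gamma$ with its off-diagonal entries negated, and take complex conjugates. This is allowed because $S$ has rational coefficients. For $s=0$ we add the value of $S$ itself to the list. Finally, the factor in Corollary~\ref{cor:tau} at $\gamma x_0$ is $\chi(\gamma(a,c))\,c^{-w}j^{-w}$. The first two factors give one of finitely many periodic functions of $x_0$, and we multiply our list by each of them. Small values of $\tc$ concern only a discrete set of $x_0$, as $c<\tc/\delta$. This proves Proposition~\ref{prop:rec}.\qed

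\section{The Modular Cocycle and Its Consequences}\label{sec:mod}

\subsection{Proof of Theorem~\ref{thm:main}}
We use the following remark several times.

\begin{lemma}\label{lem:shift}
Let $\mathbf w$ be a meromorphic row on a connected open set $U$ with $U+m\subset U$. For every $k_0\geq0$, $\mathbf w(x)$ is a combination of finitely many rows $\mathbf w(x+mk)$, $k\ge k_0$, with coefficients meromorphic on $U$.
\end{lemma}

\begin{proof}
The minors formed from the rows with $k\ge k_0$ are translates of the minors formed from the rows with $k\ge0$. So the two spans have the same dimension, and one contains the other.
\end{proof}

Put $\mathbf F=\mathbf F^{1/2}$. We first remove the restriction $|j|>\delta$.

\begin{lemma}\label{lem:global}
For every $\gamma$ and every component $H$ of $\R\setminus\{\gamma^{-1}\infty\}$ there is a row $\mathbf w$ over $\mathcal K_H$ with $\tau(\gamma x)=\mathbf w(x)\mathbf F(x)$ a.e.\ on $H$.
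\end{lemma}

\begin{proof}
Choose the sign of $\gamma$ so that $j>0$ on $H$. The case $s=0$ is contained in Proposition~\ref{prop:rec}, and $s<0$ is symmetric to $s>0$. So let $s>0$.

The sectors $U_n=\{|\arg(j-1/n)|<\pi-1/n\}$ exhaust the cut plane, and $U_n+m\subset U_n$. For small $\delta$ the row $\mathbf w^\delta_\gamma$ is defined on $U_n$. Apply Lemma~\ref{lem:shift} to it and multiply by the periodic vector $\mathbf F^\delta$. We obtain
\begin{equation}\label{translate}
\tau(\gamma x)=\sum_{k\ge k_0}\rho_k(x)\,\tau\bigl(\gamma(x+mk)\bigr)\qquad\text{a.e.\ on }U_n\cap\R .
\end{equation}
For large $k_0$ we have $|j|>1/2$ on $U_n+mk$, so~\eqref{rec} with $\delta=1/2$ applies to each term on the right. This gives a row that works on $U_n$.

Such rows form an affine space over the field of meromorphic functions on $U_n$. Its dimension does not increase with $n$, and so is eventually constant. Choose columns on which its direction space has a non-zero maximal minor. For large $n$ there is a unique row in the affine space that vanishes in those columns. These rows are compatible with restriction, and they glue.
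\end{proof}

For a bounded interval $I$, the functions on $I\cap\Q$ modulo equality a.e.\ form a vector space over $\mathcal K_I$. Let $\mathcal V(I)$ be the span of the functions $\tau\circ\gamma$ with $\gamma^{-1}\infty\notin I$. By Lemma~\ref{lem:global} it lies in the span $\mathcal U(I)$ of the components of $\mathbf F$. It has three further properties.
\begin{enumerate}
\item If $I'\subset I$, the restriction of $\mathcal V(I)$ spans $\mathcal V(I')$. Indeed, Lemma~\ref{lem:shift} applied to the row of Lemma~\ref{lem:global} gives~\eqref{translate} on the whole half-line, with $\rho_k\in\mathcal K_H$. For large $k_0$ the maps $x\mapsto\gamma(x+mk)$ have no pole in $I$. For a left half-line we use negative $k$.
\item If $\gamma^{-1}\infty\notin\bar I$, composition with $\gamma$ is a semilinear bijection from $\mathcal V(\gamma I)$ to $\mathcal V(I)$.
\item The dimension $n$ of $\mathcal V(I)$ does not depend on $I$. Given $I$ and $I'$, take $\gamma_0$ with $\gamma_0\infty\in I'$, and put $\gamma x=\gamma_0(x+k)$ with $k$ large. Then $\gamma I\subset I'$, so $\dim\mathcal V(I)\le\dim\mathcal V(I')$ by (1) and (2). Now exchange $I$ and $I'$.
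\end{enumerate}
In particular a basis of $\mathcal V(I)$ restricts to a basis of $\mathcal V(I')$.

Linear independence on an interval implies independence on every larger one. So some fixed set of components of $\mathbf F$ is a basis of $\mathcal U(I)$ for all large $I$. In these coordinates take the reduced echelon basis of $\mathcal V(I)$. It is unique, hence compatible with restriction and with translation by $m$. Its entries are therefore meromorphic on $\C$ and periodic. We obtain a periodic vector $\mathbf G$, defined a.e., which is a basis of $\mathcal V(I)$ for every $I$. The coordinates of $\tau$ in this basis are meromorphic on $\C$ and not all zero, so we may exchange one component for $\tau$.

By (2), $\mathbf G\circ\gamma$ is also a basis of $\mathcal V(I)$ when $\bar I\subset H$. So there is a unique invertible matrix over $\mathcal K_I$ satisfying~\eqref{cocycle} on $I$. By uniqueness these matrices glue along $H$ and satisfy the cocycle relation.\qed

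\subsection{Exact asymptotic expansion}

\begin{coro}\label{cor:asym}
There are finitely many functions $C_\alpha:\Q/\Z\to\C$, an integer $\kappa\ge1$, rational numbers $\lambda_\alpha$, and polynomials $P_\alpha$ of degree at most $\kappa$, with the following property. For every $\gamma\in SL(2;\Z)$ with $\gamma\infty\ne\infty$,
\[
\tau(\gamma X)=\sum_\alpha C_\alpha(X)\,\Psi_{\alpha,\gamma}(X)\qquad\text{for all large }X\in\Q .
\]
The functions $\Psi_{\alpha,\gamma}$ are real analytic for large $X$, and have complete asymptotic expansions
\[
\Psi_{\alpha,\gamma}(X)\sim X^{\lambda_\alpha X}e^{P_\alpha(X^{1/\kappa})}X^{\vartheta_{\alpha,\gamma}}\sum_{l=0}^{n-1}(\log X)^l\sum_{k\ge0}c_{\alpha,\gamma,l,k}\,X^{-k/\kappa}.
\]
\end{coro}

\begin{proof}
If $\tau$ is zero a.e., it is periodic with finitely many non-zero values modulo $\Z$, and there is nothing to prove. Otherwise put $\mathbf y(X)=\mathbf G(-1/X)$. The map $x\mapsto x/(1-x)$ sends $-1/X$ to $-1/(X+1)$ and has no pole at $0$. By Theorem~\ref{thm:main},
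\[
\mathbf y(X+1)=A(X)\,\mathbf y(X)
\]
for all large rational $X$, where $A$ is meromorphic at $\infty$ and $\det A\not\equiv0$. Such a system has a holomorphic fundamental matrix $\mathbf Y$ near the large positive reals whose columns have expansions of the displayed form; see~\cite{BT,Imm} and~\cite[Ch.~11]{vdPS}. The vector $(C_\alpha)=\mathbf Y^{-1}\mathbf y$ has period one. The map $x\mapsto\gamma(-1/x)$ has no pole at $0$ either. So $\tau(\gamma X)$ is the product of $\mathbf y(X)$ with a row meromorphic at $X=\infty$.
\end{proof}

For $\gamma X=-1/X$ this is, up to complex conjugation, the limit considered by Witten. The coefficients $C_\alpha$ and the exponentials are the same for all $\gamma$, which is the shape conjectured for knots in~\cite{GZ}.

\subsection{Proof of Theorem~\ref{thm:size}}
Consider the two elements of $SL(2;\Z)$ given by
\[
\psi_0(x)=\frac x{1+x},\qquad\psi_1(x)=\frac1{2-x}.
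\]
They map $[0,1]$ into itself, and have $j\ge1$ there. The same holds for every $\gamma$ in the monoid $\mathfrak M$ that they generate. So Proposition~\ref{prop:rec}, with $\delta=1/2$, gives $\tau(\gamma x)=\mathbf w_\gamma(x)\mathbf F(x)$ for all but finitely many $x\in[0,1]\cap\Q$. The row $\mathbf w_\gamma$ is meromorphic near $[0,1]$ and holomorphic at irrational points.

Choose finitely many $\gamma_i\in\mathfrak M$ whose rows form a basis of the span of all the $\mathbf w_\gamma$ over the meromorphic functions near $[0,1]$. Fix a non-zero maximal minor of these rows. At an irrational point where it does not vanish, Cramer's rule writes every $\mathbf w_\gamma$ as a combination of the $\mathbf w_{\gamma_i}$ with holomorphic coefficients. Finitely many irrational points remain. At each of them the $\mathbf w_\gamma$ generate a submodule of a finite free module over the ring of holomorphic germs. This ring is Noetherian, so the same conclusion holds there after adding finitely many $\gamma_i$. We also add the identity. Put $\mathbf f=(\tau\circ\gamma_i)_i$.

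Near each point of $[0,1]$, the components of $\mathbf f\circ\psi_0$ and $\mathbf f\circ\psi_1$ are now combinations of those of $\mathbf f$, a.e., with meromorphic coefficients. The coefficients are holomorphic if the point is irrational. By compactness there are a finite set $Z\subset[0,1]\cap\Q$, which we take to contain $1/2$, and constants $C_1,C_2$ such that
\begin{equation}\label{step}
\|\mathbf f(\psi_ix)\|\le C_1\operatorname{dist}(x,Z)^{-C_2}\,\|\mathbf f(x)\|\qquad(i=0,1)
\end{equation}
for all rational $x\in[0,1]\setminus Z$. If $x$ has denominator at most $c$, the factor in~\eqref{step} is at most $c^{C_3}$, because the points of $Z$ are rational.

Every rational number in $(0,1)$ other than $1/2$ is $\psi_0(x')$ or $\psi_1(x')$ for a unique $x'\in(0,1)$, and $x'$ has smaller denominator. This is the descent in the Farey tree, and it leads from $a/c$ to $1/2$ in $\Sigma(a/c)-2$ steps. Follow it, using~\eqref{step}, until it meets the finite set $Z\cup\psi_0Z\cup\psi_1Z$, on which $\mathbf f$ is bounded. This gives the first assertion.

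Yao and Knuth~\cite{YK} proved that $\sum_{0<a<c}\Sigma(a/c)=O(c\log^2c)$, which gives the second. The last follows from Markov's inequality, since the number of units modulo $c$ is at least a constant times $c/\log\log c$.\qed

\section{Conclusions and Discussions}

The nearly modular behavior found by Lawrence, Zagier and Hikami for spherical manifolds is an instance of a property of all closed 3-manifolds and all simple gauge groups. The analytic correction to the Eichler integral is replaced in general by the integrals $W_\alpha$ of~\eqref{exact}. The argument uses only the form of Corollary~\ref{cor:tau}, so it applies also to manifolds containing links with fixed colors.

Several things are not proved here. Our cocycle is meromorphic, and we do not locate its poles or compute its rank. We do not identify the exponentials in Corollary~\ref{cor:asym} with Chern--Simons invariants. Nor do we exclude the factors $X^{\lambda X}$ and the fractional powers in the exponent, which the general theory of difference equations allows. Finally, Theorem~\ref{thm:size} is only an upper bound. The volume conjecture, and the question raised in~\cite{Hik} of how much the invariants know about the fundamental group, require showing that particular coefficients $C_\alpha$ are not zero.

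\end{document}
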